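\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{note}[thm]{Note}
\newtheorem{example}[thm]{Example}
\renewcommand{\qedsymbol}{q.e.d.}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\begin{document}

\title[Discriminant complements]
{Discriminant Complements which are not K$(\pi,1)$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction.}
This paper concerns the extent to which the K$(\pi,1)$ theorem for Artin groups of finite type holds for other discriminants. Let $f$ be a holomorphic function germ with an isolated critical point, and let $U(f)$ be the complement of the discriminant in the base of its miniversal deformation. If $f$ is simple, that is, of type $A$, $D$ or $E$, then $U(f)$ is a K$(\pi,1)$ for the Artin group of that type \cite{brieskorn, deligne}. Finite models for these spaces are built from lattices of noncrossing partitions in \cite{brady, bradywatt, bessis}.

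Two generalisations of this theorem, both associated with Arnol'd, Brieskorn, Pham and Thom, date from the 1970s. The first allows an arbitrary Coxeter group. The affine case is proved in \cite{ps}, a general proof has been announced in \cite{openai}, and \cite{dual} shows that the noncrossing partition complexes always have the right homotopy type. The second, often called Thom's conjecture, asserts that $U(f)$ is aspherical for every $f$. Kn\"orrer \cite{knorrer} showed that the analogous statement for complete intersections fails. Allcock \cite{allcock} deduced the conjecture for singularities of modality one from a conjecture on the curvature of finite reflection arrangements. As far as we know, the hypersurface problem has remained open.

We prove that Thom's conjecture is false. The space $U(x^3+y^9)$ is not aspherical (Theorem~\ref{t:main}). This singularity has modality two, and is the third term of the series $x^3+y^{3j}$ which starts with $D_4$. Moreover, failure is typical. The conjecture fails for the general ordinary point of multiplicity $d\ge3$ in $n\ge2$ variables, unless it is one of $D_4$, $\widetilde E_6$ and $\widetilde E_7$ (Theorem~\ref{t:ordinary}). It fails for the general $\mu$-constant deformation of $x^p+y^q$ for all but finitely many pairs $p,q\ge3$ (Theorem~\ref{t:curves}). Our proofs are by contradiction and do not say which higher homotopy group is non-zero.

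The method also disproves the conjecture of Kontsevich and Zorich \cite{kz} that every component of a stratum of holomorphic abelian differentials is an orbifold K$(\pi,1)$. Several of its known cases again come from Artin groups of finite type \cite{lm}. We show that it fails for $\HH(2,2,2)$, in genus four, and for infinitely many strata with a single zero (Theorem~\ref{t:strata}).

The obstruction is a count of dimensions. Pham \cite{pham} observed that $x^3+y^9$ deforms to a curve with an $E_6$ point and an $E_8$ point, although its general $\mu$-constant deformation does not; see also \cite{dg}. The Artin group of type $E_6\times E_8$, together with a central element, gives a copy of $\ZZ^{15}$ in the fundamental group. We show that the fundamental group is unchanged by the $\mu$-constant deformation, while the homotopy dimension of the space drops to at most $14$. Smith theory then lets us pass from general singularities to particular ones.

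The model for this argument is the non-asphericity of generic sections of arrangements \cite{hattori} and of the fibres studied in \cite{dps}. Fundamental groups of discriminant complements and their braid monodromy have been studied by L\"onne \cite{lonne}. The use of cyclic covers to detect their elements is taken from \cite{ct}, and the proof of Proposition~\ref{p:seven} follows a method of Looijenga \cite{looijenga1}. Non-aspherical strata of meromorphic differentials in genus one appear in \cite{chqy}; we do not use that work.

Section 2 fixes notation and bounds the homotopy dimension. In section 3 we prove the invariance of the fundamental group, and in section 4 we construct its free abelian subgroups. Section 5 compares the two numbers. Section 6 applies Smith theory, first to $x^3+y^9$ and then to strata.

\section{Discriminants and their complements.}
For the general theory see \cite{agv} and \cite{looijenga}. We write $J(F)$ for the ideal generated by the partial derivatives of $F$. Let $f:(\CC^n,0)\to(\CC,0)$ have an isolated critical point with Milnor number $\mu=\mu(f)$. Choose polynomials $\varphi_1=1,\varphi_2,\dots,\varphi_\mu$ giving a basis of the Milnor algebra $\CC\{x\}/J(f)$. Let $B$ be their span, with the metric in which they are orthonormal, and let $B'$ be the span of $\varphi_2,\dots,\varphi_\mu$.

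We work in a small ball $|x|\le\epsilon$ and with $\lambda$ in a much smaller ball about $0\in B$, so that $f+\lambda$ has $\mu$ critical points, counted with multiplicity. The \emph{discriminant} $D$ is the set of $\lambda$ for which $0$ is a critical value of $f+\lambda$. The \emph{bifurcation set} $\Sigma$ is the set of $u\in B'$ for which $f+u$ has fewer than $\mu$ distinct critical values. Each is the zero set of a non-zero holomorphic function.

The \emph{local complement} of a hypersurface at a point is its complement in a small ball about that point. Its homotopy type does not depend on the radius. It can be computed from any other neighbourhood basis for which the inclusions of the complements are homotopy equivalences.

\begin{definition}
We write $U(f)$ for the local complement of $D$ at $0$, and $G(f)$ for its fundamental group.
\end{definition}

\begin{note}\label{n:product}
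The family $f+\lambda$ is a versal deformation of the germ $\{f=0\}$, so the homotopy type of $U(f)$ depends only on that germ. Versality is open. Thus if the zero set of $f+\lambda$ has singular points with germs $g_1,\dots,g_l$, the maps classifying the deformations of these germs combine to give a submersion at $\lambda$ to the product of their miniversal bases. In particular the local complement of $D$ at $\lambda$ is homotopy equivalent to $U(g_1)\times\dots\times U(g_l)$.
\end{note}

We use the Zariski--van Kampen theorem in the following form.

\begin{lemma}\label{l:vk}
Let $P(c,u)$ be a monic polynomial in $c$ whose coefficients are bounded holomorphic functions on a convex domain $\Omega$. Let $\Omega^\circ$ be the set of $u$ for which its roots are distinct, and let $u_0\in\Omega^\circ$. Then the fundamental group of $\{P\ne0\}\subset\CC\times\Omega$ is the quotient of the free group $\pi_1(\{c:P(c,u_0)\neq0\})$ by the relations $\beta(\xi)=\xi$, where $\beta\in\pi_1(\Omega^\circ,u_0)$ acts by braid monodromy.
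\end{lemma}
\begin{proof}
Over $\Omega^\circ$ we have a fibre bundle with a section given by a large constant, so the fundamental group is a semidirect product. Restoring the divisors over $\Omega\setminus\Omega^\circ$ kills their meridians. These can be taken in the section, and they normally generate $\pi_1(\Omega^\circ)$ because $\Omega$ is simply connected.
\end{proof}

Now let $f$ be \emph{weighted homogeneous}, of weight $d$ for positive integer weights $w_1,\dots,w_n$. This term will always include the requirement that the critical point be isolated. The weight of a polynomial is the largest weight of its monomials. We take each $\varphi_i$ to be homogeneous for these weights and write $B=B_-\oplus B_+$, where $B_-$ is spanned by the $\varphi_i$ of weight less than $d$ and $B_+$ by the others. We set
\[ k(f)=\dim B_-. \]
For small $s\in B_+$ the function $f+s$ is semi-weighted homogeneous and has Milnor number $\mu$ at the origin. So it has no other critical point, and $U(f+s)$ is the local complement of $D$ at $s$.

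The group $\CC^*$ acts on $\CC^n$ by $\tau\cdot x=(\tau^{w_i}x_i)$ and on polynomials by $(\tau\cdot F)(x)=\tau^dF(\tau^{-1}\cdot x)$. It fixes $f$ and acts on $B_-$ with positive weights and on $B_+$ with non-positive weights. Suppose that $|\tau|\le1$ and that $\lambda$ and $\tau\cdot\lambda$ both lie in our ball. Then $\tau$ carries the $\mu$ critical points of $f+\lambda$ to those of $f+\tau\cdot\lambda$ and multiplies the critical values by $\tau^d$. In this sense $D$ and $\Sigma$ are invariant.

\begin{lemma}\label{l:filtered}
Let $F=f+\lambda$ with $\lambda\in B_-$. The $\varphi_i$ form a basis of $\CC[x]/J(F)$, and each polynomial of weight at most $e$ is congruent to a combination of the $\varphi_i$ of weight at most $e$. If it lies in $J(F)$, it is a sum of terms $\alpha_i\partial_iF$ of weight at most $e$.
\end{lemma}
\begin{proof}
The leading forms $\partial_if$ of the $\partial_iF$ form a regular sequence. If the top weight terms of a sum $\sum\alpha_i\partial_iF$ cancel, we can therefore lower the weights of its terms using the Koszul relations. This gives the last statement and shows that the leading forms of elements of $J(F)$ lie in $J(f)$. The rest follows by induction on weight.
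\end{proof}

We say that a statement holds for \emph{general} $s\in B_+$ if it holds on an open dense subset of a neighbourhood of $0$. A space has \emph{homotopy dimension} at most $m$ if it is homotopy equivalent to a CW complex of dimension at most $m$. By the Andreotti--Frankel theorem this is so for a Stein manifold of complex dimension $m$.

\begin{proposition}\label{p:dim}
For general $s\in B_+$ the space $U(f+s)$ has homotopy dimension at most $k(f)$.
\end{proposition}
\begin{proof}
Choose an analytic Whitney stratification of $(B,D)$ near $0$. A general $s$ lies in a stratum of dimension at least $\dim B_+$. By local topological triviality \cite{gm}, the local complement at $s$ is homotopy equivalent to the complement of $D$ in a normal slice. The slice is a ball of complex dimension at most $k(f)$, and the complement of a hypersurface in a ball is Stein.
\end{proof}

\section{Invariance of the fundamental group.}
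In this section $f$ is weighted homogeneous and $w_i<d/2$ for all $i$. Thus every polynomial of degree at most two has weight less than $d$. We set $B'_-=B'\cap B_-$ and study how this subspace meets $\Sigma$.

\begin{definition}
Let $F=f+u$ with $u\in B'_-$. A \emph{degeneracy} $Y$ of $F$ is either a pair of distinct critical points $a,b$ with $F(a)=F(b)$, or a critical point $a$ together with a line $\CC v$ in the kernel of the Hessian at $a$. We associate to $Y$ the functional
\[ \ell_Y(\varphi)=\varphi(a)-\varphi(b)\quad\mbox{ or }\quad\ell_Y(\varphi)=d_a\varphi(v) \]
respectively, which is well defined up to a scalar.
\end{definition}

The point $u$ lies in $\Sigma$ if and only if $F$ has a degeneracy. We regard $Y$ as a subscheme of length two of the critical scheme of $F$. The functional $\ell_Y$ vanishes on constants and on $J(F)$, and the form $\ell_Y(\varphi\psi)$ is non-degenerate on the coordinate ring of $Y$. Hence the ideal of $Y$ is the largest ideal in the kernel of $\ell_Y$.

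\begin{lemma}\label{l:independent}
The restriction of $\ell_Y$ to $B'_-$ is non-zero. If $Y$ and $Y'$ are distinct degeneracies of $F$, then the restrictions of $\ell_Y$ and $\ell_{Y'}$ are linearly independent.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:filtered}, a combination of these functionals which vanishes on $B'_-$ vanishes on all polynomials of weight less than $d$. As $\ell_Y$ is non-zero on some linear function, the first statement follows.

Suppose that $Y\ne Y'$ and that, after rescaling, $\ell_Y=\ell_{Y'}$ in weights less than $d$. Let $L$ be the affine line spanned by $Y$ and let $\varphi$ be an affine function vanishing on $L$. For every affine function $\psi$ we have $\ell_{Y'}(\varphi\psi)=\ell_Y(\varphi\psi)=0$, so $\varphi$ vanishes on $Y'$. Thus $Y\cup Y'$ is a subscheme of $L$, of length three or four.

Since the critical points are isolated, some $\partial_iF$ is not identically zero on $L$. It vanishes on $Y\cup Y'$, so its restriction to $L$ has degree at least three. Its weight is less than $d$. Hence some coordinate $x_j$ which is non-constant on $L$ has $3w_j<d$. But $1,x_j,x_j^2,x_j^3$ span the coordinate ring of $Y\cup Y'$. So $\ell_Y=\ell_{Y'}$ on all polynomials and $Y=Y'$, a contradiction.
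\end{proof}

\begin{lemma}\label{l:reduced}
If $h$ is a reduced equation for $\Sigma$, then the restriction of $h$ to $B'_-$ is non-zero and reduced.
\end{lemma}
\begin{proof}
Let $Z$ be an irreducible component of $\Sigma\cap B'_-$, let $u$ be a general point of $Z$ and let $F=f+u$. The tangent space $T$ of $Z$ at $u$ has codimension at most one in $B'_-$. Near $u$ in $Z$ the critical points vary holomorphically, their Milnor numbers are constant, and the same pairs of critical values coincide.

Move along $Z$ with velocity $\varphi\in T$. The critical value at a critical point $a$ has derivative $\varphi(a)$. Differentiating $d_aF=0$ gives $d_a\varphi+\mathrm{Hess}_aF(\dot a,\cdot)=0$. Hence $\ell_Y(\varphi)=0$ for every degeneracy $Y$. By Lemma~\ref{l:independent}, $T$ has codimension one and $F$ has exactly one degeneracy $Y$.

If $Y$ is a pair of points, then all critical points are non-degenerate, and near $u$ the set $\Sigma$ is given by the equality of two critical values. Their difference has differential $\ell_Y$.

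Otherwise $Y$ is supported at a point $a$ of corank one, of type $A_m$ say. This type is constant along $Z$, so each $\varphi\in T$ lies in $\CC+J(F)$ in the local ring at $a$. The local Milnor algebra is $\CC[y]/(y^m)$ for an affine function $y$, and by Lemma~\ref{l:filtered} the image of $B_-$ in it contains $y$ and $y^2$. As $T$ has codimension one, $m=2$. Near $u$ the set $\Sigma$ is then the locus on which the $A_2$ point persists, which again has an equation with differential $\ell_Y$.

In both cases $\Sigma$ is smooth at $u$ and transverse to $B'_-$. So the restriction of $h$ vanishes to order one along $Z$.
\end{proof}

\begin{proposition}\label{p:onto}
Let $\Omega$ be a small ball about $0$ in $B'$. For every sufficiently small $s\in B_+$ and every ball $\Omega_s\subset\Omega$ about $s$, the map $\pi_1(\Omega_s\setminus\Sigma)\to\pi_1(\Omega\setminus\Sigma)$ is surjective.
\end{proposition}
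\begin{proof}
Choose a line through $0$ in $B'_-$ which is not contained in $\Sigma$. On a small polydisc we may take $h$ to be a Weierstrass polynomial in the direction of this line. By Lemma~\ref{l:reduced}, it has distinct roots on some nearby parallel line lying in $B'_-$. The polydisc contains a smaller ball about $0$, so its complement of $\Sigma$ carries all of $\pi_1(\Omega\setminus\Sigma)$. Lemma~\ref{l:vk} now gives a compact connected graph $K\subset(B'_-\cap\Omega)\setminus\Sigma$ for which $\pi_1(K)\to\pi_1(\Omega\setminus\Sigma)$ is surjective.

Choose $\eta>0$ so that $K+s'\subset\Omega\setminus\Sigma$ for all $s'\in B_+$ with $|s'|<\eta$, and let $|s|<\eta$. For $0<\tau\le1$ we have $|\tau^{-1}\cdot s|\le|s|$. Hence
\[ (\tau\cdot K)+s=\tau\cdot(K+\tau^{-1}\cdot s) \]
lies in $\Omega\setminus\Sigma$. For small $\tau$ it lies in $\Omega_s$. By first translating and then shrinking, we have homotoped $K$ into $\Omega_s\setminus\Sigma$.
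\end{proof}

\begin{thm}\label{t:invariance}
For all sufficiently small $s\in B_+$, the inclusion $U(f+s)\subset U(f)$ induces an isomorphism $G(f+s)\cong G(f)$.
\end{thm}
\begin{proof}
Write $\lambda=c+u$ with $c\in\CC$ and $u\in B'$. Then $D$ is the zero set of the monic polynomial in $c$ whose roots are the negatives of the $\mu$ critical values of $f+u$. All the roots vanish at $u=0$ and at $u=s$. So $U(f)$ and $U(f+s)$ are homotopy equivalent to the complements of $D$ in $\CC\times\Omega$ and $\CC\times\Omega_s$, for small balls $\Omega$ and $\Omega_s$. Apply Lemma~\ref{l:vk} to both, with $u_0\in\Omega_s\setminus\Sigma$. The generators are the same, and by Proposition~\ref{p:onto} so are the relations.
\end{proof}

\section{Free abelian subgroups.}
Let $f$ have an isolated critical point and let $N$ be a prime. The spaces
\[ M_\lambda=\{(x,w):|x|\le\epsilon,\ w^N=f(x)+\lambda(x)\},\qquad\lambda\in U(f), \]
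are Milnor fibres of $f-w^N$ and form a fibre bundle over $U(f)$. Let $\rho_N$ be the monodromy representation of $G(f)$ on $V_N(f)=H_n(M_\lambda;\CC)$. This space has dimension $(N-1)\mu(f)$. The deck transformation $\delta:w\mapsto e^{2\pi i/N}w$ has no non-zero fixed vector in it, because the quotient of $M_\lambda$ by $\delta$ is a ball.

\begin{definition}
A homomorphism $\psi:\ZZ^r\to G(f)$ is \emph{visible} if, for each $u\ne0$, we have $\rho_N(\psi(u))\ne1$ for all sufficiently large primes $N$.
\end{definition}

A visible homomorphism is injective.

\begin{lemma}\label{l:centre}
If $f$ is weighted homogeneous of weight $d$, then an orbit of the unit circle in $U(f)$ represents a central element $z$ of $G(f)$, and $\rho_N(z)=\delta^d$.
\end{lemma}
\begin{proof}
The orbits of a circle action on a connected space are always central. The map $(x,w)\mapsto(e^{2\pi it}\cdot x,e^{2\pi idt/N}w)$ carries $M_\lambda$ to the fibre over $e^{2\pi it}\cdot\lambda$, and at $t=1$ it equals $\delta^d$.
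\end{proof}

Suppose that $g_1,\dots,g_l$ are among the singular points of the zero set of some $f+\lambda$. Note~\ref{n:product} gives a homomorphism $\prod G(g_i)\to G(f)$, which we suppress from the notation.

\begin{proposition}\label{p:visible}
Suppose that $f$ is weighted homogeneous, that $\sum\mu(g_i)<\mu(f)$ and that each $\psi_i:\ZZ^{r_i}\to G(g_i)$ is visible. Then
\[ (m,u_1,\dots,u_l)\mapsto z^m\psi_1(u_1)\cdots\psi_l(u_l) \]
is a visible homomorphism $\ZZ^{1+r_1+\dots+r_l}\to G(f)$.
\end{proposition}
\begin{proof}
A smooth fibre near the singular fibre $M_\lambda$ contains disjoint Milnor fibres of the germs $g_i-w^N$. The resulting map $\bigoplus V_N(g_i)\to V_N(f)$ commutes with $\delta$. It is injective by the exact sequence of vanishing cycles, since the $n$-dimensional Stein space $M_\lambda$ has no homology in degree $n+1$. The monodromy of $G(g_i)$ is supported in the $i$th local Milnor fibre. So $G(g_i)$ acts on $V_N(g_i)$ by its own representation $\rho_N$, and acts trivially on the other summands and on the cokernel $Q$. The hypothesis on Milnor numbers gives $Q\ne0$.

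If $m\ne0$ and $N$ does not divide $dm$, then our element acts on $Q$ as $\delta^{dm}$. This generates the same finite group as $\delta$, and so fixes no non-zero vector of $Q$. If $m=0$ and $u_i\ne0$, then our element acts non-trivially on $V_N(g_i)$ for large $N$.
\end{proof}

\begin{definition}
Let $f,g_1,\dots,g_l$ be weighted homogeneous, where $l\ge0$ and $\sum\mu(g_i)<\mu(f)$. We say that $f$ \emph{splits into} $g_1,\dots,g_l$ if some polynomial $F$, obtained from $f$ by adding terms of lower weight, has a zero set which is isomorphic at $l$ distinct points to the germs $\{g_i=0\}$. By induction on $\mu$ we define $r(f)$ to be the maximum of $1+\sum r(g_i)$ over all splittings.
\end{definition}

Adding the square of a new variable to $f$ preserves splittings, and so does not decrease $r(f)$.

\begin{example}\label{ex:simple}
If $f$ is simple then $r(f)\ge\mu(f)$. Indeed the polynomials
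\[ x^{m+1}+x^m,\quad x^2y+y^{m-1}+y^{m-2},\quad x^3+y^4+x^2y, \]
\[ x^3+xy^3+y^4,\quad x^3+y^5+xy^3 \]
split $A_m$, $D_m$, $E_6$, $E_7$, $E_8$ into $A_{m-1}$, $D_{m-1}$, $D_5$, $E_6$, $E_7$ respectively, where $D_3=A_3$. This corresponds to the familiar abelian subgroup of an Artin group of finite type generated by central elements of a chain of parabolic subgroups.
\end{example}

\begin{thm}\label{t:abelian}
If $f$ is weighted homogeneous then there is a visible homomorphism $\ZZ^{r(f)}\to G(f)$.
\end{thm}
\begin{proof}
Let $F$ give a splitting which realises $r(f)$. As $\tau\to0$, the polynomials $\tau\cdot F$ form a deformation of $f$ whose singular points tend to the origin. By versality, the $g_i$ occur together on the zero set of some $f+\lambda$. Now use induction on $\mu$ and Proposition~\ref{p:visible}.
\end{proof}

\section{General counterexamples.}
We can now compare the rank of an abelian subgroup with the dimension of the space.

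\begin{proposition}\label{p:criterion}
Let $f$ be weighted homogeneous with $w_i<d/2$ for all $i$. If $G(f)$ contains $\ZZ^{k(f)+1}$, and in particular if $r(f)>k(f)$, then $U(f+s)$ is not aspherical for general $s\in B_+$.
\end{proposition}
\begin{proof}
By Theorem~\ref{t:invariance}, $G(f+s)$ contains $\ZZ^{k(f)+1}$. If $U(f+s)$ were aspherical, the corresponding cover would be homotopy equivalent to a torus of dimension $k(f)+1$. This contradicts Proposition~\ref{p:dim}. The statement about $r(f)$ follows from Theorem~\ref{t:abelian}.
\end{proof}

\begin{example}
Let $f=x^3+y^9$. The monomials $x^iy^j$ with $i\le1$ and $j\le7$ form a basis of the Milnor algebra, and $B_+$ is spanned by $xy^6$ and $xy^7$. So $k(f)=14$. The polynomial $x^3+y^4(y-1)^5$ splits $f$ into $E_6$ and $E_8$, so $r(f)\ge15$. Hence $x^3+y^9+axy^6+bxy^7$ is a counterexample to Thom's conjecture for general $a$ and $b$.
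\end{example}

\subsection{The curves $x^p+y^q$.}
For $p,q\ge2$ set $b(p,q)=r(x^p+y^q)+1$.

\begin{lemma}\label{l:tiles}
If $p\ge3$ and $q\ge5$ then $b(p,q)\ge\frac7{12}\,p(q-4)$.
\end{lemma}
\begin{proof}
The splittings $x^p+y^{q'}(y-1)^{q''}$ show that $b$ is non-decreasing in $q$, and that $b(p,q'+q'')\ge b(p,q')+b(p,q'')$ for $q',q''\ge2$. The same holds in the first variable. Example~\ref{ex:simple} gives $b(3,5)=b(5,3)\ge9$ and $b(4,3)\ge7$. Hence
\[ b(3,q)\ge9\lfloor q/5\rfloor,\quad b(4,q)\ge7\lfloor q/3\rfloor,\quad b(5,q)\ge9\lfloor q/3\rfloor. \]
This proves the lemma for $p=3,4,5$, and every $p\ge3$ is a sum of such numbers.
\end{proof}

\begin{thm}\label{t:curves}
For all but finitely many pairs $p,q\ge3$, the space $U(x^p+y^q+s)$ is not aspherical for general $s\in B_+$.
\end{thm}
\begin{proof}
Let $f=x^p+y^q$ with $p\le q$. For each $i\le p-2$, at most $q(1-i/p)+1$ of the monomials $x^iy^j$ have lower weight than $f$. Therefore
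\[ k(f)\le q\Bigl(\frac{p+1}2-\frac1p\Bigr)+p-1. \]
We also have
\[ \frac{7p}{12}-\frac{p+1}2+\frac1p=\frac p{48}+\frac{(p-4)^2}{16p}\ge\frac p{48}. \]
So Lemma~\ref{l:tiles} gives $r(f)-k(f)\ge pq/48-10p/3$. This is positive for $q>160$, and Proposition~\ref{p:criterion} applies.
\end{proof}

\subsection{Ordinary multiple points.}
Fix $d\ge3$. A form $f$ of degree $d$ in $n$ variables with an isolated critical point has $k(f)=k_n$, where
\[ k_n=\binom{n+d-1}{n}-n. \]

\begin{lemma}\label{l:binary}
If $d\ge5$ then some such form in two variables has $r(f)>k_2$.
\end{lemma}
\begin{proof}
The projective quintic $XYZ(XY-Z^2)=0$ has $D_6$ points at $[1:0:0]$ and $[0:1:0]$ and a node at $[0:0:1]$. Take a transverse line as the line at infinity and let $f_5$ be the leading form of the affine equation. Then $r(f_5)\ge14$, while $k(f_5)=13$.

For $d>5$ let $f_d=f_{d-1}\ell$, where $\ell$ is a new linear factor. The polynomial $f_{d-1}(\ell-1)$ splits $f_d$ into $f_{d-1}$ and $d-1$ nodes. So $r(f_d)\ge r(f_{d-1})+d$, while $k(f_d)=k(f_{d-1})+d$.
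\end{proof}

\begin{lemma}\label{l:fermat}
Let $r_n=r(x_1^d+\dots+x_n^d)$. If $n\ge3$ and $(n,d)\ne(3,3)$ then $r_n>k_n$.
\end{lemma}
\begin{proof}
Set $e=\binom d2$. The form $x^d+y^d$ is the leading form of an equation of $d$ affine lines with $e$ nodes. Adding a form $g$ in other variables gives $e$ singular points of type $uv+g$. Hence
\[ r_1\ge d-1,\qquad r_2\ge1+e,\qquad r_{n+2}\ge1+e\,r_n. \]
It follows that $r_3-k_3\ge4+d(2d^2-9d+1)/6$, which is zero for $d=3$ and positive for $d\ge4$. Next, $r_4\ge1+e+e^2$. For $d=3$ this is $13$ and $k_4=11$. For $d\ge4$ we have $e^2\ge\binom{d+3}4>k_4$.

It remains to show that $k_{n+2}\le e\,k_n$ for $n\ge3$, since then $r_n\ge k_n$ implies $r_{n+2}>k_{n+2}$. Set $K_n=k_n+n$. For $n\ge3$ we have $K_n\ge\binom{n+2}2\ge10n/3$, so that $K_n\le10k_n/7$. Thus
\[ k_{n+2}<K_{n+2}=\frac{(n+d)(n+d+1)}{(n+1)(n+2)}K_n\le\frac{(d+3)(d+4)}{14}k_n\le e\,k_n, \]
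as required.
\end{proof}

\begin{thm}\label{t:ordinary}
Let $f$ be a form of degree $d\ge3$ in $n\ge2$ variables with an isolated critical point. Unless $(n,d)$ is $(2,3)$, $(2,4)$ or $(3,3)$, the space $U(f+s)$ is not aspherical for general $s\in B_+$.
\end{thm}
\begin{proof}
The degree $d$ part of $J(f)$ is the tangent space to the $GL_n$ orbit of $f$. So every form near $f$ is linearly equivalent to $f+s$ for a small $s\in B_+$. By Theorem~\ref{t:invariance}, the isomorphism type of $G(f)$ is locally constant on the space of forms with an isolated critical point. This space is connected. By Theorem~\ref{t:abelian} and Lemmas~\ref{l:binary} and~\ref{l:fermat}, $G(f)$ contains $\ZZ^{k_n+1}$ for one such form, and hence for all of them. Now apply Proposition~\ref{p:criterion}.
\end{proof}

\section{Symmetric counterexamples.}
Proposition~\ref{p:criterion} says nothing about a given singularity such as $x^3+y^9$, where the homotopy dimension may be larger. In this section we count dimensions in the fixed set of a symmetry instead. We use Smith's theorem that the fixed set of a smooth action of $\ZZ/p$ on a contractible manifold is $\FF_p$-acyclic, for $p$ prime \cite[Chapter III]{bredon}.

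\begin{lemma}\label{l:smith}
Let $\iota$ be a diffeomorphism of prime order $p$ of a connected aspherical manifold $Y$. Let $X$ be a component of its fixed set, of homotopy dimension at most $m$, and let $y\in X$. Then the subgroup of $\pi_1(Y,y)$ fixed by $\iota_*$ does not contain $\ZZ^{m+1}$.
\end{lemma}
\begin{proof}
Lift $\iota$ to the universal cover so that it fixes a point over $y$. The lift has order $p$, so its fixed set $\widetilde X$ is $\FF_p$-acyclic and in particular connected. Thus $\widetilde X$ is a component of the preimage of $X$. A subgroup $A$ fixed by $\iota_*$ commutes with the lift and so acts freely on $\widetilde X$. Then $\widetilde X/A$ covers $X$, and
$H_{m+1}(A;\FF_p)=H_{m+1}(\widetilde X/A;\FF_p)=0$.
\end{proof}

\subsection{The curve $x^3+y^9$.}
Give $x$ and $y$ the weights $3$ and $1$, and set
\[ f_t=x^3+(1-t)xy^6+ty^9. \]
We let $t$ range over the connected set where $4(1-t)^3+27t^2\ne0$ and $t\ne-2$. The first condition makes the critical point isolated, with $\mu=16$. The second says that $\partial_yf_t$ is not a multiple of $y^8-xy^5$. So for all these $t$ we may use the basis
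\[ y^j\ \ (0\le j\le7),\qquad xy^j\ \ (0\le j\le4),\qquad y^j(y^8-xy^5)\ \ (0\le j\le2) \]
and the same space $B$. Note that $f_{t'}-f_t\in B_+$.

Let $\iota$ be the action of $-1\in\CC^*$, which sends $F$ to $-F(-x,-y)$. Its fixed space $B^\iota$ consists of the odd polynomials in $B$. It is the sum of the line spanned by $\partial f_t/\partial t=y^9-xy^6$ and the seven-dimensional space
\[ B_-^\iota=\langle y,\,y^3,\,y^5,\,y^7,\,x,\,xy^2,\,xy^4\rangle. \]
By Euler's identity, $f_t+\eta y$ has a smooth zero set for $\eta\ne0$. So the fixed set $X_t$ of $\iota$ in $U(f_t)$ is the complement of a hypersurface in a ball of $B^\iota$, and is non-empty and connected. We take a base point in $X_t$ and let $C_t$ be the subgroup of $G(f_t)$ fixed by $\iota_*$.

\begin{proposition}\label{p:eight}
Each $C_t$ contains $\ZZ^8$.
\end{proposition}
\begin{proof}
For $t'$ near $t$ the inclusion $U(f_{t'})\subset U(f_t)$ commutes with $\iota$. By Theorem~\ref{t:invariance} it induces an isomorphism $C_{t'}\cong C_t$. So we may assume that $t=0$.

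For small $\eta\ne0$ the polynomial $x^3+x(y^2-\eta)^3$ lies in $f_0+B^\iota$. Its zero set has two singular points, of type $E_7$, which are exchanged by $(x,y)\mapsto(-x,-y)$. In Note~\ref{n:product} we may take the classifying map of the second point to be that of the first composed with $\iota$. With a base point in $X_0$, the local fundamental group is then $G(E_7)\times G(E_7)$, and $\iota_*$ exchanges the factors. By Example~\ref{ex:simple} and Theorem~\ref{t:abelian} there is a visible map $\ZZ^7\to G(E_7)$. Using it for both factors, Proposition~\ref{p:visible} embeds $\ZZ\times\ZZ^7\times\ZZ^7$ in $G(f_0)$. Since $\iota$ commutes with the circle action, $\iota_*$ fixes $z$. It therefore fixes all the elements $(m,u,u)$.
\end{proof}

We turn to $f_1=x^3+y^9$.

\begin{lemma}\label{l:versal}
Let $F=f_1+\lambda$ with $0\ne\lambda\in B_-^\iota$. Then $B_-^\iota$ spans the odd part of $\CC[x,y]/(F,F_x,F_y)$.
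\end{lemma}
\begin{proof}
The algebra $M=\CC[x,y]/J(F)$ is the sum of an even and an odd part, and by Lemma~\ref{l:filtered}, $B_-^\iota$ is a hyperplane in the odd part. If the lemma fails, then $Fv\in B_-^\iota$ for every even $v\in M$.

Let $\chi:M\to\CC$ be the coefficient of the basis element of weight $10$. It vanishes on odd polynomials and on polynomials of weight at most $9$. The form $\chi(uv)$ is non-degenerate, because this is true in the associated graded algebra, which is the Milnor algebra of $f_1$. Now $\chi(yFv)=0$ for even $v$ by weight, and for odd $v$ by parity. So $yF=0$ in $M$, and Lemma~\ref{l:filtered} gives
\[ yF=(\alpha_1(y)x+\alpha_0(y))F_x+\beta(y)F_y,\qquad\deg\beta\le2. \]
Write $F=x^3+P(y)x+Q(y)$, where $\deg P\le4$ and $Q$ is odd and monic of degree $9$. Comparing powers of $x$ gives $\alpha_1=y/3$, $\alpha_0=0$ and
\[ \beta P'=\tfrac23\,yP,\qquad\beta Q'=yQ. \]
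The last equation shows that $\beta$ is even and of the form $(y^2-\eta)/9$, so that $Q'/Q=9y/(y^2-\eta)$. If $\eta\ne0$ this has residues $9/2$, which is impossible for a polynomial $Q$. Hence $\eta=0$ and $Q=y^9$. Then $yP'=6P$, so $P=0$. Thus $\lambda=0$, a contradiction.
\end{proof}

\begin{proposition}\label{p:seven}
The space $X_1$ has homotopy dimension at most $7$.
\end{proposition}
\begin{proof}
We use coordinates $(\lambda,t)$ on $B^\iota$, corresponding to $F=f_t+\lambda$ with $\lambda=\sum\lambda_i\varphi_i\in B_-^\iota$. By Lemma~\ref{l:filtered} such a polynomial has exactly $16$ critical points in $\CC^2$. So here $D$ is simply the set where the affine curve $F=0$ is singular. It contains the axis $\lambda=0$. It is invariant under $\CC^*$, which fixes $t$ and acts on $\lambda$ with positive weights.

Let $S$ be a sphere about $0$ in $B_-^\iota$. By Lemma~\ref{l:versal} and Nakayama's lemma, near each point of $S\times\{1\}$ there are holomorphic functions $\xi_i(\lambda,t)$ with
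\[ \partial F/\partial t\equiv\sum\xi_i\varphi_i\pmod{(F,F_x,F_y)}. \]
This says that the vector field $\partial/\partial t-\sum\xi_i\,\partial/\partial\lambda_i$ lifts to the total space of the family of curves. It is therefore tangent to $D$. Patch these fields by a partition of unity. We obtain smooth lifts, tangent to $D$, of the two real coordinate fields of the $t$-plane. After adding multiples of the generator of the action of the positive reals, they are also tangent to $S\times\Delta$, where $\Delta$ is a small disc about $1$. Since $S$ is compact, their flows trivialise $(S\times\Delta)\setminus D$ over $\Delta$.

Hence, for every ball $\Lambda$ about $0$ in $B_-^\iota$ and every small $\Delta$, the space $(\Lambda\times\Delta)\setminus D$ is homotopy equivalent to $(B_-^\iota\times\{1\})\setminus D$, compatibly with inclusions. The same is therefore true of $X_1$. The latter space is a smooth affine variety of dimension $7$.
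\end{proof}

Propositions~\ref{p:eight} and~\ref{p:seven} show that the conclusion of Lemma~\ref{l:smith} fails for $\iota$ acting on $U(f_1)$. This proves our main theorem.

\begin{thm}\label{t:main}
The complement of the discriminant in the miniversal deformation of $x^3+y^9$ is not a K$(\pi,1)$.
\end{thm}

\subsection{Strata of abelian differentials.}
Let $\HH(\kappa)$ be the orbifold of pairs $(C,\omega)$, where $C$ is a compact Riemann surface of genus $g$ and $\omega$ is a holomorphic $1$-form whose zeros have orders $\kappa$. Let $Y(\kappa)$ be the space of triples consisting of $C$, the line $\CC\omega$ and a level $3$ structure on $C$. This is a complex manifold on which $Sp_{2g}(\ZZ/3)$ acts, and a finite cover of $\HH(\kappa)$ is a $\CC^*$-bundle over it. If a component of $\HH(\kappa)$ is an orbifold K$(\pi,1)$, then the corresponding components of $Y(\kappa)$ are aspherical. Otherwise the homotopy sequence of the bundle would make their universal covers finite-dimensional K$(\ZZ,2)$'s.

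Fix an odd prime $p$ and set $m_1=3(p-1)$ and $m_2=m_3=m_4=1-p$. Let $\Pi$ be the affine plane $\sum m_iz_i=1$ in $\CC^4/\CC(1,1,1,1)$, and let
\[ V=\{z\in\Pi:0<|z_i-z_j|<1\mbox{ for }i\ne j\}. \]

\begin{lemma}\label{l:pure}
The inclusion of $V$ in the complement of the hyperplanes $z_i=z_j$ identifies $\pi_1(V)$ with the pure braid group on four strands.
\end{lemma}
\begin{proof}
A one-dimensional flat of the arrangement corresponds to a partition of the indices into two blocks $I$ and $I'$. The sum $m_I=\sum_{i\in I}m_i$ has $|m_I|\ge2$. So the flat meets $\Pi$ in one point, which we call a vertex, and there the two values of the coordinates differ by $1/m_I$. Thus $\Pi$ is a generic affine plane. By the Zariski--Lefschetz theorem \cite{gm}, the complement of the six lines $z_i=z_j$ in $\Pi$ has the same fundamental group as the complement of the arrangement.

The function $\nu=\max|z_i-z_j|$ is proper and convex on $\Pi$ and is at most $1/2$ at the vertices. A point with $\nu>1/2$ lies on at most one of the lines. Moving it towards a vertex, chosen on that line if there is one, strictly decreases $\nu$. Patching these directions gives a vector field on $\{\nu>1/2\}$ which is tangent to the lines and decreases $\nu$. Its flow shows that $V$ is homotopy equivalent to the complement of the lines.
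\end{proof}

Let $R$ be the orbifold of genus one curves $E$ with four distinct points $z_i$, the last three unordered, for which $\sum m_iz_i$ is the divisor of a function $h$. It has dimension three. Its coarse space is affine, since it is closed in the affine variety $M_{1,4}/S_3$. To a point of $R$ we associate the curve $C$ given by $w^p=h$, the form $\omega=w\,dz$, and the automorphism $\iota:w\mapsto e^{2\pi i/p}w$, which preserves $\CC\omega$.

If $p$ does not divide $m_i$, then $\omega$ has order $m_i+p-1$ at the single point over $z_i$. Otherwise it has order $m_i/p$ at each of $p$ points. So $(C,\omega)\in\HH(\kappa)$, where
\[ \kappa=(2,2,2)\ \mbox{ if } p=3,\qquad\kappa=(4p-4)\ \mbox{ if } p\ge5. \]
After a choice of level structure, $\iota$ determines an element of order $p$ in $Sp_{2g}(\ZZ/3)$ which fixes the resulting point of $Y(\kappa)$. Let $X$ be the component of its fixed set through this point. The topological type of the action of $\iota$ on $C$, with the zeros of $\omega$ marked, is constant along $X$. So at every point of $X$ the quotient $C/\iota$ has genus one, and $\omega^p$ descends to a $p$-differential with divisor $\sum m_iz_i$. This reverses the construction above. Hence $X$ is a finite orbifold cover of a component of $R$. In particular it is a smooth affine threefold.

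\begin{proposition}\label{p:four}
For a suitable choice of $X$, the image of $\pi_1(X)$ in $\pi_1(Y(\kappa))$ contains $\ZZ^4$.
\end{proposition}
\begin{proof}
Let $\Delta^*=\{\tau:\mathrm{Im}\,\tau>1\}/\ZZ$. For $(z,\tau)\in V\times\Delta^*$ the points $z_i$ are distinct in $E=\CC/(\ZZ+\tau\ZZ)$, and $\sum m_iz_i$ is principal by Abel's theorem. This gives a map $V\times\Delta^*\to R$, and we choose $X$ over the component containing its image.

By Lemma~\ref{l:pure}, $\pi_1(V\times\Delta^*)$ contains the group $\ZZ^4$ generated by $\pi_1(\Delta^*)$ and the full twists on the first two, three and four strands. In the mapping class group of $E$ with its four marked points, these generators become the Dehn twists about a non-separating curve and three nested separating curves. The four curves are disjoint, essential and pairwise non-isotopic, so $\ZZ^4$ embeds in this mapping class group.

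A subgroup $A$ of finite index in $\ZZ^4$ lifts to $\pi_1(X)$. Suppose that $u\in A$ is trivial in $\pi_1(Y(\kappa))$. Its monodromy on $C$ commutes with $\iota$ and is isotopic to the identity relative to the zeros of $\omega$. By the Birman--Hilden theorem for cyclic covers \cite{bh}, the isotopy can be chosen to commute with $\iota$. Each $z_i$ is a branch point or the image of a zero, so the isotopy descends to $E$ relative to the four points. Hence $u$ is trivial.
\end{proof}

The image of $\pi_1(X)$ is fixed by $\iota_*$, and $X$ has homotopy dimension at most three. By Lemma~\ref{l:smith}, the component of $Y(\kappa)$ containing $X$ is not aspherical. We have therefore proved the following.

\begin{thm}\label{t:strata}
The stratum $\HH(2,2,2)$, and the stratum $\HH(4p-4)$ for each prime $p\ge5$, has a connected component which is not an orbifold K$(\pi,1)$.
\end{thm}

\end{document}
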